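\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfe{{\mathbf e}}\def\bfh{{\mathbf h}}
\def\bfn{{\mathbf n}}\def\bfv{{\mathbf v}}\def\bfx{{\mathbf x}}
\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\calC{{\mathcal C}}\def\calE{{\mathcal E}}\def\calF{{\mathcal F}}
\def\calI{{\mathcal I}}\def\calU{{\mathcal U}}\def\calW{{\mathcal W}}
\def\dbC{{\mathbb C}}\def\dbN{{\mathbb N}}\def\dbQ{{\mathbb Q}}
\def\dbR{{\mathbb R}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\grB{{\mathfrak B}}\def\grJ{{\mathfrak J}}\def\grS{{\mathfrak S}}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}
\def\alp{{\alpha}}\def\bfalp{{\boldsymbol \alpha}}
\def\bet{{\beta}}\def\bfbet{{\boldsymbol \beta}}
\def\gam{{\gamma}}\def\bfgam{{\boldsymbol \gamma}}
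\def\del{{\delta}}\def\tet{{\theta}}\def\bftet{{\boldsymbol \theta}}
\def\lam{{\lambda}}\def\bflam{{\boldsymbol \lambda}}
\def\bfxi{{\boldsymbol \xi}}\def\ome{{\omega}}\def\Ome{{\Omega}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Subconvexity and paucity]{Subconvexity and paucity for systems of diagonal equations of consecutive degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems made up of $r\ge 2$ diagonal equations of each degree $1,\ldots ,k$, with highly non-singular coefficient matrices. We prove the Hardy-Littlewood asymptotic formula in $s\ge (k(k+1)-c_k)r$ variables, where $c_k>0$ depends only on $k$. This passes the convexity barrier by a positive proportion of the variables. For the associated symmetric systems we solve the paucity problem in any number of variables. The main new ingredient is a power saving for every Gowers norm of a truncated Weyl sum, regarded as a function of its coefficients.
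\end{abstract}
\maketitle

\section{Introduction}
Let $k\ge 2$ and $r\ge 2$. The subject of this paper is the system
\begin{equation}\label{1.1}
\sum_{i=1}^s c_{li}^{(j)}x_i^j=h_{jl}\quad (1\le j\le k,\ 1\le l\le r),
\end{equation}
in which the $c_{li}^{(j)}$ and $h_{jl}$ are integers. We suppose throughout that each of the $k$ matrices $(c_{li}^{(j)})_{l,i}$ is \emph{highly non-singular}, meaning that $s\ge r$ and that none of its $r\times r$ minors vanishes. The lines through a general point of a smooth diagonal complete intersection of $r$ hypersurfaces of degree $k$, for example, are described by such a system. Write $N_s(B;\bfh)$ for the number of integral solutions of (\ref{1.1}) with $1\le x_i\le B$, and put
\[
K=\tfrac12 k(k+1).
\]
The total degree of the system is $rK$, so the expected main term for $N_s(B;\bfh)$ has order $B^{s-rK}$. A Weyl sum of length $B$ typically has size $B^{1/2}$. Any treatment of the minor arcs that takes absolute values under the integral sign therefore requires $s-rK>s/2$, which is to say $s>2rK$. This is the \emph{convexity barrier}. We show that it can be passed in every degree, by a number of variables proportional to $r$.

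\begin{theorem}\label{theorem1.1}
For each $k\ge 2$ there is a number $c_k>0$ with the following property. Whenever $r\ge 2$ and $s\ge (2K-c_k)r$, there is a number $\del>0$ such that, uniformly in $\bfh$,
\[
N_s(B;\bfh)=\grS(\bfh)\grJ(\bfh)B^{s-rK}+O(B^{s-rK-\del}).
\]
Here $\grS(\bfh)$ and $\grJ(\bfh)$ are the singular series and singular integral defined in \S6, and both converge absolutely. If the system with $\bfh={\mathbf 0}$ has non-singular solutions over $\dbR$ and over every $\dbQ_p$, then it has $\gg B^{s-rK}$ integral solutions with $1\le |x_i|\le B$.
\end{theorem}

The same method applies to the symmetric system
\begin{equation}\label{1.2}
\sum_{i=1}^s c_{li}^{(j)}(x_i^j-y_i^j)=0\quad (1\le j\le k,\ 1\le l\le r).
\end{equation}
For $B\in \dbN$, let $M_s(B)$ be the number of its integral solutions with $1\le x_i,y_i\le B$. Exactly $B^s$ of these are diagonal, in the sense that $\bfx=\bfy$.

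\begin{theorem}\label{theorem1.2}
Let $k\ge 2$ and $r\ge 2$, and let $c_k$ be as in Theorem \ref{theorem1.1}. When $2s\ge (2K-c_k)r$, there are positive numbers $\calC$ and $\del$ such that
\[
M_s(B)=B^s+\calC B^{2s-rK}+O(B^{2s-rK-\del}).
\]
When $2s<(2K-c_k)r$, one has $M_s(B)=B^s+O(B^{s-c_kr/2+\eps})$.
\end{theorem}

Thus there is a paucity of non-diagonal solutions precisely when $s<rK$. At the critical point $s=rK$ one has $M_s(B)\sim (1+\calC)B^s$, with contributions of the same order from the diagonal and from the product of local densities. For $(K-c_k/2)r\le s<rK$ the non-diagonal solutions obey the Hardy-Littlewood formula, even though the diagonal ones outnumber them by a power of $B$. That power can be arbitrarily large when $r$ is large.

For $s>2rK$, the asymptotic formula in Theorem \ref{theorem1.1} is a consequence of the main conjecture in Vinogradov's mean value theorem \cite{BDG2016, Woo2016, Woo2019} and the analysis of Brandes and Parsell \cite{BP2017}. The barrier has also been reached for systems of diagonal cubic forms by Br\"udern and Wooley \cite{BW2016}, and for mixed cubic and quadratic systems by Brandes and Wooley \cite{BrW2021}. The latter authors point out that to go further one needs methods that avoid mean values. For quadratic forms, Kloosterman's refinement is such a method \cite{HB1996}.

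In higher degree, the subconvex results known to us concern equations of special shape. Br\"udern and Wooley treat pairs of cubic forms with a block structure \cite{BW2014} and a cubic form with two linear slices \cite{BW2019}. They solve the paucity problem for the related triples of equations in \cite{BW2022}, and that paper was our starting point. Wooley \cite{Woo2022, Woo2023} attains $s=2K$ in the Hilbert-Kamke problem and in the inhomogeneous cubic Vinogradov system. Browning, Munshi and Wang \cite{BMW2026} handle a cubic fourfold of Perazzo type. Precise information about non-diagonal solutions that are outnumbered by diagonal ones is rarer still. The Segre cubic is the best known example \cite{Bre2007, VW1995}.

Our results have some limitations. The constant $c_k$ is effective but very small, since one step of the argument costs a factor $2^{4K}$. For moderate $r$, therefore, Theorem \ref{theorem1.1} gives $s\ge 2rK$. The method needs every degree from $1$ to $k$ to be present, and as in \cite{BW2019, Woo2022, Woo2023} the linear equations are counted in the total degree. It says nothing about $r=1$. Indeed, for $r=1$ and $k=2$ the critical mean value may have order $B^3\log B$ (see \cite{BB2010}), so that Theorem \ref{theorem1.2} would then be false.

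The proof has two parts. Where the Weyl sums have roughly their typical size, we look for cancellation in the integral itself. Repeated use of Cauchy's inequality, in the manner of Gowers \cite{Gow2001} and Green and Tao \cite{GT2010}, bounds the integral by a product of $\lfloor r/2\rfloor$ uniformity norms of truncated Weyl sums. We estimate these norms by shifting the variable of summation, a device used to obtain subconvex bounds by Wooley \cite{Woo2022, Woo2023} and by Brandes and Hughes \cite{BH2022}. The new observation is that the differences defining the norm may be taken along torsion points, and that these are fixed by a whole subgroup of shifts. Where the Weyl sums are abnormally large, we show that the set of large values has less additive structure than a subgroup would have. This saves a fixed power of $B$ for every two equations of each degree.

We collect notation and two standard estimates in \S2. The uniformity norms are treated in \S3, and the large values in \S4. In \S5 we combine the two arguments by decomposing each Weyl sum according to its size. The Hardy-Littlewood method then yields Theorem \ref{theorem1.1} in \S6, and Theorem \ref{theorem1.2} is deduced in \S7.

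Throughout, $B$ is a large natural number. A statement involving $\eps$ is asserted for every $\eps>0$. Implicit constants may depend on $\eps$, $k$, $r$, $s$, the coefficients $c_{li}^{(j)}$ and any parameter declared to be fixed, but never on $\bfh$. We put $e(z)=e^{2\pi iz}$ and $\dbT=\dbR/\dbZ$, and $\|z\|$ is the distance from $z$ to the nearest integer. Compact groups carry their Haar probability measure.

\section{Infrastructure and shifts}
Write $G=\dbT^k$ and $m=\lfloor r/2\rfloor$, so that $2m\le r\le 3m$. For $\bftet\in G$ define
\[
\psi(x;\bftet)=\tet_1x+\ldots +\tet_kx^k\quad \text{and}\quad f(\bftet)=\sum_{1\le x\le B}e(\psi(x;\bftet)).
\]
With $\bfalp=(\alp_{jl})\in \dbT^{kr}$ we associate the points $\bfgam_i=\bfgam_i(\bfalp)\in G$ having coordinates
\[
\gam_{ij}=\sum_{l=1}^r c_{li}^{(j)}\alp_{jl}\quad (1\le j\le k).
\]
High non-singularity has the following consequence.
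\begin{equation}\label{2.1}
\text{\emph{If $|\calI|\le r$, then the homomorphism $\bfalp\mapsto (\bfgam_i)_{i\in \calI}$ maps $\dbT^{kr}$ onto $G^{\calI}$.}}
\end{equation}
We often use the fact that a continuous surjective homomorphism of compact groups preserves Haar measure.

The two theorems will be treated together. Let $w\in \{1,2\}$, write $z^{[1]}=z$ and $z^{[2]}=|z|^2$, and put
\[
F=f\quad (w=1),\qquad F=|f|^2-B\quad (w=2).
\]
Our object of study is the integral
\begin{equation}\label{2.2}
R(B)=\int_{\dbT^{kr}}F(\bfgam_1)\cdots F(\bfgam_s)e(-\bfalp\cdot \bfh)\d\bfalp .
\end{equation}
When $w=1$, this equals $N_s(B;\bfh)$. When $w=2$ and $\bfh={\mathbf 0}$, it counts the solutions of (\ref{1.2}) in which $x_i\ne y_i$ for every $i$. In either case the number of variables is $ws$.

For $t\in \dbZ$, define the automorphism $T^t$ of $G$ by
\[
\psi(x;T^t\bftet)=\psi(x+t;\bftet)-\psi(t;\bftet).
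\]
Its matrix is triangular with ones on the diagonal. It leaves the coordinate $\tet_k$ unchanged, and with $\bfe_1=(1,0,\ldots ,0)$ it satisfies $T^t(\bftet+\bet\bfe_1)=T^t\bftet+\bet\bfe_1$. For $\bfn\in \dbZ^k$, the binomial theorem gives
\begin{equation}\label{2.3}
\bfn\cdot T^t\bftet=\bfn\cdot \bftet+\sum_{l=1}^{k-1}t^l\Lambda_l(\bfn;\bftet),\quad \text{where}\quad \Lambda_l(\bfn;\bftet)=\sum_{j=1}^{k-l}\binom{j+l}{j}n_j\tet_{j+l}.
\end{equation}
Moving the range of summation by $t$ alters at most $2|t|$ terms, and hence
\begin{equation}\label{2.4}
|e(\psi(t;\bftet))f(T^t\bftet)-f(\bftet)|\le 2|t|.
\end{equation}
We note also that, for all $\tet_2,\ldots ,\tet_k$, one has
\begin{equation}\label{2.5}
\int_0^1|f(\bftet)|^2\d\tet_1=B.
\end{equation}

Two estimates from the literature are required. For $U>0$ put
\[
\calE(U)=\{\bftet\in G:|f(\bftet)|\ge U\}.
\]

\begin{lemma}\label{lemma2.1}
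One has $\mes \calE(U)\ll B^{K+\eps}U^{-2K}$.
\end{lemma}

\begin{proof}
This follows from the bound $\int_G|f|^{2K}\ll B^{K+\eps}$, which is the main conjecture in Vinogradov's mean value theorem \cite{BDG2016, Woo2016, Woo2019}.
\end{proof}

\begin{lemma}\label{lemma2.2}
There is a number $C_0=C_0(k)\ge 1$ with the following property. Suppose that $L\in \dbN$, $A\ge 2$ and
\[
\Bigl| \sum_{1\le t\le L}e(\psi(t;\bftet))\Bigr|\ge L/A.
\]
Then there is a natural number $q\ll A^{C_0}$ with $\|q\tet_j\|\ll A^{C_0}L^{-j}$ $(1\le j\le k)$.
\end{lemma}

\begin{proof}
This form of Weyl's inequality is \cite[Proposition 4.3]{GT2012}. There the polynomial is expanded in binomial coefficients, and one passes to the monomial basis by multiplying $q$ by $k!$.
\end{proof}

\section{Uniformity norms of truncated Weyl sums}
When $\Phi$ is a bounded function on a torus, write $\partial_\bfxi \Phi(\bftet)=\Phi(\bftet+\bfxi)\overline{\Phi(\bftet)}$. For closed subgroups $H_1,\ldots ,H_d$ of the torus, put
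\[
[\Phi;H_1,\ldots ,H_d]=\int_{H_1}\cdots \int_{H_d}\int \partial_{\bfxi_1}\cdots \partial_{\bfxi_d}\Phi(\bftet)\d\bftet \d\bfxi_d\cdots \d\bfxi_1.
\]
This expression is symmetric in the subgroups. Parseval's identity shows that
\begin{equation}\label{3.1}
[\Phi;H]=\sum_{\bfn\in H^\perp}|\widehat\Phi(\bfn)|^2,
\end{equation}
where $H^\perp$ is the group of characters trivial on $H$. Consequently $[\Phi;H_1,\ldots ,H_d]$ is non-negative, and it does not decrease when one of the $H_i$ is replaced by a closed subgroup. The Gowers norm of a function on $G$ is defined by $\|\Phi\|_{U^d}^{2^d}=[\Phi;G,\ldots ,G]$, with $d$ copies of $G$.

We call a function $\phi:G\to \dbC$ \emph{admissible} if $|\phi|\le 1$, if $\phi$ has Lipschitz constant $O(B^{k+1})$, and if one of the following holds for all $\bftet\in G$ and $t\in \dbZ$:
\begin{enumerate}
\item[(a)] $e(\psi(t;\bftet))\phi(T^t\bftet)=\phi(\bftet)+O(|t|B^{-1/2})$;
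\item[(b)] $\phi(T^t\bftet)=\phi(\bftet)+O(|t|B^{-1/2})$, and $\int_0^1\phi(\bftet)\d\tet_1=0$.
\end{enumerate}
The functions used in \S5 will be of type (a) when $w=1$, and of type (b) when $w=2$.

Fix $d\ge 2$ and put $P=B^{1/(4d)}$. Let $Z=\{\bftet\in G:\tet_k=0\}$, and for a prime $p$ let $G_p=\{\bftet\in G:p\bftet={\mathbf 0}\}$. The first lemma removes one differencing step, provided that the others are taken along torsion points.

\begin{lemma}\label{lemma3.1}
Let $\phi$ be admissible and let $0\le j\le d-2$. Suppose that $p_1,\ldots ,p_j$ are primes not exceeding $2P$ and that $\bfxi_i\in G_{p_i}$. Put $\Phi=\partial_{\bfxi_1}\cdots \partial_{\bfxi_j}\phi$. Then
\[
[\Phi;Z,G]\le [\Phi;Z]+O(P^{-1}).
\]
Moreover, one has $[\phi;Z]\ll P^{-1}$.
\end{lemma}

\begin{proof}
For $\bfn\in \dbZ^k$ with $n_k=0$, define
\begin{equation}\label{3.2}
\mu(\bfn)=\int_0^1\biggl| \int_{\dbT^{k-1}}\Phi(\bftet)e(-\bfn\cdot \bftet)\d\tet_1\cdots \d\tet_{k-1}\biggr|^2\d\tet_k.
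\end{equation}
This is the sum of $|\widehat\Phi|^2$ over the frequencies whose first $k-1$ coordinates agree with those of $\bfn$. Hence $\sum_\bfn \mu(\bfn)\le 1$ and $\mu({\mathbf 0})=[\Phi;Z]$. For $\bfz\in Z$, the mean of $\partial_\bfz\Phi$ equals $\sum_\bfn \mu(\bfn)e(\bfn\cdot \bfz)$. It follows that
\begin{equation}\label{3.3}
[\Phi;Z,G]=\sum_\bfn \mu(\bfn)^2\le [\Phi;Z]+\sup_{\bfn\ne {\mathbf 0}}\mu(\bfn).
\end{equation}

Put $q=p_1\cdots p_j$, and let $t$ run over $q,2q,\ldots ,\lceil P\rceil q$. Then $t\ll B^{1/4}$. Since $p_i\mid t$, we have $T^t\bfxi_i=\bfxi_i$ and $e(\psi(t;\bfxi_i))=1$. Suppose first that $j\ge 1$, or that $\phi$ is of type (b). The phases occurring in (a) cancel on differencing, and so in these cases
\[
\Phi(T^t\bftet)=\Phi(\bftet)+O(B^{-1/4}).
\]
The map $T^t$ preserves each coset of $Z$, together with its measure. We may thus replace $\bftet$ by $T^t\bftet$ in the inner integral of (\ref{3.2}). Averaging over $t$ and applying Schwarz's inequality, we obtain
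\begin{equation}\label{3.4}
\mu(\bfn)\ll \int_G\Bigl| P^{-1}\sum_t e(\bfn\cdot T^t\bftet)\Bigr|^2\d\bftet +B^{-1/2}.
\end{equation}
Suppose that $\bfn\ne {\mathbf 0}$, and let $i$ be the least index with $n_i\ne 0$, so that $i<k$. By (\ref{2.3}), the coefficient of $\tet_{i+1}$ in $\bfn\cdot T^t\bftet$ is $n_{i+1}+(i+1)n_it$. The characters in (\ref{3.4}) are therefore distinct, and orthogonality gives $\mu(\bfn)\ll P^{-1}$.

If $j=0$ and $\phi$ is of type (a), then (\ref{3.4}) holds with $\bfn\cdot T^t\bftet+\psi(t;\bftet)$ in place of $\bfn\cdot T^t\bftet$. The coefficient of $\tet_1$ is now $n_1+t$, so that $\mu(\bfn)\ll P^{-1}$ for every $\bfn$, including $\bfn={\mathbf 0}$.

The first assertion now follows from (\ref{3.3}). The second has just been proved for type (a), while for type (b) one has $[\phi;Z]=0$.
\end{proof}

On average over $p$, differencing along $G_p$ has almost the same effect as differencing along $G$. This allows us to iterate Lemma \ref{lemma3.1}.

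\begin{lemma}\label{lemma3.2}
For fixed $d\ge 2$, every admissible function $\phi$ satisfies $\|\phi\|_{U^d}^{2^d}\ll B^{-1/(5d)}$.
\end{lemma}

\begin{proof}
Let ${\mathbb E}_p$ denote the average over the primes $p\in (P,2P]$. Suppose that $|\Psi|\le 1$ and that $\Psi$ has Lipschitz constant $O(B^{k+1})$. Then $\sum_\bfn |\bfn|^2|\widehat\Psi(\bfn)|^2\ll B^{2k+2}$, so the frequencies with $|\bfn|>B^{k+2}$ contribute $O(B^{-2})$ to $\sum_\bfn |\widehat\Psi(\bfn)|^2$. Any other non-zero $\bfn$ lies in $G_p^\perp=p\dbZ^k$ for only $O(1)$ primes $p>P$. By (\ref{3.1}) and Chebyshev's estimate, therefore,
\begin{equation}\label{3.5}
{\mathbb E}_p[\Psi;G_p]\le [\Psi;G]+O(P^{-1}\log P).
\end{equation}

For $0\le j\le d-1$ put
\[
b_j={\mathbb E}_{p_1}\cdots {\mathbb E}_{p_j}[\phi;Z,G_{p_1},\ldots ,G_{p_j}].
\]
Let $j\le d-2$. We apply (\ref{3.5}) to $\Psi=\partial_\bfz\partial_{\bfxi_1}\cdots \partial_{\bfxi_j}\phi$, and average over $\bfz\in Z$, $\bfxi_i\in G_{p_i}$ and the primes $p_i$. Using also Lemma \ref{lemma3.1}, we find that
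\[
b_{j+1}\le {\mathbb E}_{p_1}\cdots {\mathbb E}_{p_j}[\phi;Z,G_{p_1},\ldots ,G_{p_j},G]+O(P^{-1}\log P)\le b_j+O(P^{-1}\log P).
\]
The same lemma shows that $b_0\ll P^{-1}$. Hence $\|\phi\|_{U^d}^{2^d}\le b_{d-1}\ll P^{-1}\log P$, and this suffices.
\end{proof}

From now on we take
\begin{equation}\label{3.6}
d=4K\quad \text{and}\quad \eta=(5d2^d)^{-1}.
\end{equation}
The next lemma supplies the cancellation in (\ref{2.2}). It is important that the number of applications of Schwarz's inequality is independent of $r$.

\begin{lemma}\label{lemma3.3}
Suppose that $r\le s\le 2rK$ and that $\phi_1,\ldots ,\phi_s$ are admissible. Then
\[
\int_{\dbT^{kr}}\phi_1(\bfgam_1)\cdots \phi_s(\bfgam_s)e(-\bfalp\cdot \bfh)\d\bfalp \ll B^{-\eta m}.
\]
\end{lemma}

\begin{proof}
Since $r-m\ge r/2$, we can partition $\{m+1,\ldots ,s\}$ into sets $\calI_1,\ldots ,\calI_d$, possibly empty, each having at most $r-m$ elements. Put
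\[
\Psi_0(\bfalp)=e(-\bfalp\cdot \bfh)\prod_{i=1}^m\phi_i(\bfgam_i)\quad \text{and}\quad \Psi_j(\bfalp)=\prod_{i\in \calI_j}\phi_i(\bfgam_i)\quad (1\le j\le d).
\]
For $j\ge 1$, the function $\Psi_j$ is invariant under translation by the closed subgroup
\[
V_j=\{\bfalp\in \dbT^{kr}:\text{$\bfgam_i(\bfalp)={\mathbf 0}$ for all $i\in \calI_j$}\}.
\]
Average the integrand over translates by $V_d$, and apply Schwarz's inequality to remove $\Psi_d$. This gives
\[
\Bigl| \int \Psi_0\cdots \Psi_d\d\bfalp \Bigr|^2\le \int_{V_d}\int (\partial_\bfv\Psi_0)\cdots (\partial_\bfv\Psi_{d-1})\d\bfalp \d\bfv .
\]
For $1\le j<d$, the function $\partial_\bfv\Psi_j$ is again bounded by $1$ and invariant under $V_j$. Induction and H\"older's inequality therefore yield
\[
\Bigl| \int \Psi_0\cdots \Psi_d\d\bfalp \Bigr|^{2^d}\le [\Psi_0;V_1,\ldots ,V_d].
\]
The character $e(-\bfalp\cdot \bfh)$ disappears after two differences. By (\ref{2.1}), applied to $\{1,\ldots ,m\}\cup \calI_j$, the homomorphism $(\bfgam_1,\ldots ,\bfgam_m)$ maps each $V_j$ onto $G^m$. Thus the right hand side equals $\prod_{i\le m}\|\phi_i\|_{U^d}^{2^d}$, and the conclusion follows from Lemma \ref{lemma3.2}.
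\end{proof}

\section{Simultaneous large values}
Lemma \ref{lemma2.1} and (\ref{2.1}) bound the measure of the set on which $r$ of the sums $f(\bfgam_i)$ are large. In this section we gain a power of $B$ for each of $m$ further large sums. For non-zero integers $a$ and $b$, write $H(a,b)=\max\{|a|,|b|\}/\gcd (a,b)$.

\begin{lemma}\label{lemma4.1}
Let $a,b$ be non-zero integers, let $y,z\in \dbR$, and let $\zeta>0$. The set of $\tet\in \dbT$ with $\|a\tet-y\|\le \zeta$ and $\|b\tet-z\|\le \zeta$ has measure $O(\zeta^2+\zeta/H(a,b))$.
\end{lemma}

\begin{proof}
Multiplication by $\gcd(a,b)$ preserves measure, so we may suppose that $a$ and $b$ are coprime and that $a\ge |b|$. The first condition places $\tet$ within $\zeta/a$ of one of the points $(y+j)/a$ with $1\le j\le a$. The second then requires that $\|b(y+j)/a-z\|\le 2\zeta$. As $bj$ runs through all residues modulo $a$, this holds for at most $4\zeta a+1$ values of $j$.
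\end{proof}

Put $\kappa=(15C_0k)^{-1}$. In the rest of this section $\ome>0$ is fixed, and we suppose that
\begin{equation}\label{4.1}
\tau\ge \ome,\quad u=\tfrac12-\tau\ge \ome,\quad U=B^{1/2+\tau}\quad \text{and}\quad \rho=B^{-2K\tau}.
\end{equation}
If $\Ome$ were the characteristic function of a subgroup of measure $\rho$ in a compact abelian group, then one would have $\sum |\widehat\Ome|^3=\rho^2$. The following lemma improves on this for a majorant of the set of large values.

\begin{lemma}\label{lemma4.2}
There is a measurable function $\Ome:G\to [0,1]$, equal to $1$ on $\calE(U/2)$, such that
\[
\int_G\Ome(\bftet)\d\bftet\ll \rho B^\eps \quad \text{and}\quad \sum_{\bfn\in \dbZ^k}|\widehat\Ome(\bfn)|^3\ll \rho^2B^{\eps-\kappa \tau u}.
\]
\end{lemma}

\begin{proof}
Write $\calE=\calE(U/4)$, $L=\lfloor U/8\rfloor$ and $A=B^{\kappa\tau u}$, and define
\[
\Ome(\bftet)=L^{-1}\sum_{t=1}^L1_\calE(T^{-t}\bftet).
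\]
By (\ref{2.4}), this function equals $1$ on $\calE(U/2)$. Its integral is $\mes \calE$, which is $O(\rho B^\eps)$ by Lemma \ref{lemma2.1}. By (\ref{2.5}), each circle in the direction $\bfe_1$ meets $\calE$ in measure at most $16B^{-2\tau}$. Since $T^{-t}$ permutes these circles, we have
\begin{equation}\label{4.2}
\int_0^1 1_\calE(\bftet)\d\tet_1\le 16B^{-2\tau}\quad \text{and}\quad \int_0^1\Ome(\bftet)\d\tet_1\le 16B^{-2\tau}.
\end{equation}

Let $\Gamma$ be the set of $\bfn$ with $|\widehat\Ome(\bfn)|\ge \rho/A$, and let $\calU$ be the set of first coordinates of elements of $\Gamma$. We claim that
\begin{equation}\label{4.3}
|\calU|\le B^{2\tau}/A.
\end{equation}
Assume this for the moment. For each $n_1$, Parseval's identity and (\ref{4.2}) give
\[
\sum_{n_2,\ldots ,n_k}|\widehat\Ome(\bfn)|^2\le \int_{\dbT^{k-1}}\Bigl( \int_0^1\Ome(\bftet)\d\tet_1\Bigr)^2\d\tet_2\cdots \d\tet_k\ll \rho B^{\eps-2\tau}.
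\]
Since $\widehat\Ome(\bfn)\ll \rho B^\eps$, the frequencies in $\Gamma$ contribute $O(\rho^2B^\eps/A)$ to $\sum |\widehat\Ome|^3$. The remaining frequencies contribute at most $(\rho/A)\int \Ome^2\ll \rho^2B^\eps/A$. It is therefore enough to prove (\ref{4.3}).

Suppose that (\ref{4.3}) fails. A change of variable shows that
\begin{equation}\label{4.4}
\widehat\Ome(\bfn)=\int_\calE W_\bfn(\bftet)\d\bftet,\quad \text{where}\quad W_\bfn(\bftet)=L^{-1}\sum_{t=1}^Le(-\bfn\cdot T^t\bftet).
\end{equation}
The function $W_\bfn(\bftet)e(n_1\tet_1)$ is independent of $\tet_1$. Also $|f|^2$ is a trigonometric polynomial in $\tet_1$ of degree less than $B$, so that $\calE$ meets each circle in the direction $\bfe_1$ in $O(B)$ intervals. Hence $\widehat\Ome(\bfn)\ll B/|n_1|$ for $n_1\ne 0$, and every element of $\calU$ is $O(B^{K+2})$.

Put $V=B^{2\tau}A^{-4}$ and $J=\lceil 2A^2\rceil$, and note that $1<V\ll L$. Let $a\in \calU$ be non-zero. An integer $b$ with $H(a,b)<V$ is the product of a divisor of $a$ and an integer of modulus less than $V$, so there are $O(VB^\eps)$ such integers. For small $\eps$ one has $JVB^\eps=o(B^{2\tau}/A)$. We can thus choose successively $J$ elements of $\Gamma$, with non-zero first coordinates, such that any two of them satisfy $H(n_1,n_1')\ge V$.

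For each chosen $\bfn$, let $\calW(\bfn)$ be the set of $\bftet\in \calE$ with $|W_\bfn(\bftet)|\ge A^{-2}$. As $B$ is large, we have $\mes \calE\le A\rho/2$. It then follows from (\ref{4.4}) that $\mes \calW(\bfn)\ge \rho/(2A)$. The measures of these $J$ subsets of $\calE$ add up to at least $A\rho$. By inclusion and exclusion, there are two distinct chosen frequencies $\bfn$ and $\bfn'$ with
\begin{equation}\label{4.5}
\mes (\calW(\bfn)\cap \calW(\bfn'))\ge \frac{A\rho}{2J^2}\gg \rho A^{-3}.
\end{equation}

Now let $\bftet$ belong to this intersection. We apply Lemma \ref{lemma2.2} to $W_\bfn$ and to $W_{\bfn'}$, recalling (\ref{2.3}), and multiply the two resulting denominators. We obtain a natural number $q\ll A^{4C_0}$ such that
\begin{equation}\label{4.6}
\|q\Lambda_l(\bfn;\bftet)\|+\|q\Lambda_l(\bfn';\bftet)\|\ll A^{4C_0}L^{-l}\quad (1\le l\le k-1).
\end{equation}
The form $\Lambda_l(\bfn;\bftet)$ involves only $\tet_{l+1},\ldots ,\tet_k$, and the coefficient of $\tet_{l+1}$ is $(l+1)n_1$. Fix $q$, and integrate over $\tet_1,\tet_2,\ldots ,\tet_k$ in this order. By (\ref{4.2}), the condition $\bftet\in \calE$ confines $\tet_1$ to a set of measure $O(B^{-2\tau})$. By Lemma \ref{lemma4.1}, the $l$-th condition in (\ref{4.6}) confines $\tet_{l+1}$ to a set of measure $O(A^{8C_0}L^{-l}V^{-1})$. Summing over $q$, we deduce that
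\[
\mes (\calW(\bfn)\cap \calW(\bfn'))\ll A^{8C_0k}B^{-2\tau}L^{k-K}V^{1-k}\ll A^{12C_0k}\rho B^{-(K-k)u}.
\]
In the last step we used the identity $2k\tau+(K-k)(\frac12+\tau)=2K\tau+(K-k)u$. But $K-k\ge 1$ and $A^{12C_0k+3}\le B^{u/2}$. The last estimate therefore contradicts (\ref{4.5}) for large $B$, and (\ref{4.3}) follows.
\end{proof}

Fourier expansion converts this bound into the required saving.

\begin{lemma}\label{lemma4.3}
Let $\calI$ be a set of $r+m$ indices, and let $\bfxi_i\in G$ for $i\in \calI$. Then the set of $\bfalp\in \dbT^{kr}$ for which $\bfgam_i+\bfxi_i\in \calE(U/2)$ for all $i\in \calI$ has measure $O(\rho^rB^{\eps-\kappa\tau um})$.
\end{lemma}

\begin{proof}
The measure in question is at most
\begin{equation}\label{4.7}
\int_{\dbT^{kr}}\prod_{i\in \calI}\Ome(\bfgam_i+\bfxi_i)\d\bfalp \le \sum \prod_{i\in \calI}|\widehat\Ome(\bfn_i)|.
\end{equation}
Here the sum is over the families $\bfn_i\in \dbZ^k$ $(i\in \calI)$ satisfying $\sum_i c_{li}^{(j)}n_{ij}=0$ for all $j$ and $l$. To justify (\ref{4.7}), replace $\Ome$ by its Fej\'er means, which converge to it boundedly in $L^1$.

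By high non-singularity, any $m$ of the $\bfn_i$ determine the other $r$. Arrange $\calI$ in a circle, and consider the $r+m$ blocks of $m$ consecutive indices. Each index lies in $m$ blocks. Put $p=(r+m)/m$, so that $p\ge 3$. H\"older's inequality, with one factor for each block, bounds the right hand side of (\ref{4.7}) by
\[
\Bigl( \sum_{\bfn\in \dbZ^k}|\widehat\Ome(\bfn)|^p\Bigr)^m\ll \bigl( \rho^{p-1}B^{\eps-\kappa\tau u}\bigr)^m,
\]
where we have used Lemma \ref{lemma4.2}. It remains to note that $(p-1)m=r$.
\end{proof}

\section{A decomposition according to size}
Throughout this section we suppose that $s\ge r+m$. Recall (\ref{3.6}), and put
\[
\tau_0=\frac{\eta}{12K},\quad c_k=\frac{\kappa\tau_0}{18}\quad \text{and}\quad \Delta=2rK-ws.
\]
Thus $c_k$ depends only on $k$, and $\Delta$ measures the distance below the convexity barrier. We fix a number $\ome$ with $0<\ome\le \tau_0$.

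For $z\ge 0$ let $\chi_1(z)=\min\{1,\max\{0,2-z\}\}$. For $\lam=2,4,8,\ldots$ put
\[
\chi_\lam(z)=\chi_1(z/\lam)-\chi_1(2z/\lam).
\]
These non-negative functions add up to $1$, and for $\lam>1$ the function $\chi_\lam$ is supported on $[\lam/2,2\lam]$. Define $g_\lam=f^{[w]}\chi_\lam(B^{-1/2}|f|)$. This vanishes unless $\lam\le 2B^{1/2}$, and we consider only such $\lam$. For $\bet\in \dbT$ put
\[
F_{\lam,\bet}(\bftet)=\begin{cases} g_\lam(\bftet),&\text{when $w=1$,}\\ g_\lam(\bftet)-g_\lam(\bftet+\bet\bfe_1),&\text{when $w=2$.}\end{cases}
\]
In view of (\ref{2.5}), in both cases we have
\begin{equation}\label{5.1}
F(\bftet)=\sum_\lam \int_0^1F_{\lam,\bet}(\bftet)\d\bet .
\end{equation}

The function $(2\lam B^{1/2})^{-w}F_{\lam,\bet}$ is admissible, uniformly in $\lam$ and $\bet$. Indeed, the map
\[
z\mapsto (2\lam B^{1/2})^{-w}z^{[w]}\chi_\lam(B^{-1/2}|z|)
\]
is bounded by $1$ on $\dbC$, and has Lipschitz constant $O(B^{-1/2})$. It commutes with rotations when $w=1$, and it is non-negative and invariant under rotations when $w=2$. Since $f$ has Lipschitz constant $O(B^{k+1})$, the required properties follow from (\ref{2.4}). When $w=2$, the subtraction in $F_{\lam,\bet}$ ensures that the mean over $\tet_1$ vanishes.

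Given $\bflam=(\lam_1,\ldots ,\lam_s)$, write $\calF=\prod_{i=1}^sF_{\lam_i,\bet_i}(\bfgam_i)$. For measurable $\grB\subseteq \dbT^{kr}$, define
\[
\Xi_\bflam(\grB)=\int_{\dbT^s}\int_\grB \calF e(-\bfalp\cdot \bfh)\d\bfalp \d\bfbet \quad \text{and}\quad \Xi_\bflam^*(\grB)=\int_{\dbT^s}\int_\grB |\calF|\d\bfalp \d\bfbet .
\]
We omit $\grB$ when it is the whole torus. By (\ref{5.1}), the integral $R(B)$ is the sum of the $O((\log B)^s)$ terms $\Xi_\bflam$.

We attach three parameters to $\bflam$. Let $B^\tau$ be its $(r+m)$-th largest entry, put $u=\frac12-\tau$, and write the product of its $r$ largest entries as $B^{r\tau}D$. Then $\tau\ge 0$, $B^u\ge \frac12$ and $D\ge 1$. Since $m\le r$, we have $\lam_1\cdots \lam_s\le B^{s\tau}D^2$, and consequently
\begin{equation}\label{5.2}
|\calF|\le \prod_{i=1}^s(2\lam_iB^{1/2})^w\ll B^{ws(1-u)}D^4=B^{ws-rK+\Delta u}\,B^{2rK\tau}D^4.
\end{equation}
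Our first estimate is the one given by convexity.

\begin{lemma}\label{lemma5.1}
For every $\bflam$ one has $\Xi_\bflam^*\ll B^{ws-rK+\Delta u+\eps}D^{-2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma2.1}, the support of $F_{\lam,\bet}$ has measure $O(B^\eps \lam^{-2K})$. Apply (\ref{2.1}) to the indices of the $r$ largest entries of $\bflam$. For each $\bfbet$, we find that $\calF$ is supported on a set of measure $O(B^{\eps-2rK\tau}D^{-2K})$. The lemma follows from (\ref{5.2}), because $K\ge 3$.
\end{proof}

The results of \S\S3 and 4 improve on this estimate in complementary ranges of $\tau$.

\begin{lemma}\label{lemma5.2}
Suppose that $\Delta\ge 0$ and $u\ge \ome$. Then
\[
\Xi_\bflam\ll B^{ws-rK+(\Delta-2c_kr)u+\eps}.
\]
When $\tau\ge \tau_0$, the same bound holds for $\Xi_\bflam^*$.
\end{lemma}

\begin{proof}
Suppose first that $\tau\ge \tau_0$, so that (\ref{4.1}) is in force. For each of the $r+m$ largest entries $\lam_i$, the function $F_{\lam_i,\bet_i}$ is supported on at most two translates of $\calE(U/2)$. Lemma \ref{lemma4.3} and (\ref{5.2}) then show that
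\begin{equation}\label{5.3}
\Xi_\bflam^*\ll B^{ws-rK+\Delta u-\kappa\tau_0um+\eps}D^4.
\end{equation}

Suppose next that $\tau<\tau_0$. Since $s\le 2rK$, we may apply Lemma \ref{lemma3.3} for each $\bfbet$. With (\ref{5.2}), this gives
\[
\Xi_\bflam\ll B^{ws-rK+\Delta u}B^{2rK\tau-\eta m}D^4.
\]
Here $2rK\tau\le 6mK\tau_0=\eta m/2$, and $\eta/2\ge \kappa\tau_0u$. Hence (\ref{5.3}) holds with $\Xi_\bflam$ in place of $\Xi_\bflam^*$.

In either case, we take the geometric mean of this bound and that of Lemma \ref{lemma5.1}, with weights $\frac13$ and $\frac23$ respectively. The powers of $D$ cancel. Since $\kappa\tau_0m/3\ge 2c_kr$, the lemma follows.
\end{proof}

Summation over $\bflam$ already gives an upper bound below the square-root level.

\begin{lemma}\label{lemma5.3}
Whenever $s\ge r+m$, one has $R(B)\ll B^\eps (B^{ws-rK}+B^{ws/2-c_kr})$.
\end{lemma}

\begin{proof}
When $\Delta<0$, this is immediate from Lemma \ref{lemma5.1}. Suppose then that $\Delta\ge 0$. The exponent in Lemma \ref{lemma5.2} is linear in $u$. Apart from $\eps$, it equals $ws-rK$ at $u=0$ and $ws/2-c_kr$ at $u=\frac12$. The terms with $u\ge \ome$ are therefore acceptable. By Lemma \ref{lemma5.1}, the others contribute $O(B^{ws-rK+\Delta\ome+\eps})$, and we may take $\ome$ as small as we please.
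\end{proof}

\section{The Hardy-Littlewood dissection}
We now suppose that $ws\ge (2K-c_k)r$, so that $\Delta\le c_kr$ and $s\ge 2r$. Put
\[
\sigma=\frac{1}{20kr},\quad Q=B^\sigma \quad \text{and}\quad \ome=\min \Bigl\{ \tau_0,\frac{\sigma}{2C_0rK}\Bigr\}.
\]
For $Y\in \{Q,2Q\}$, let $\grM(Y)$ be the union of the boxes
\[
\{\bfalp\in \dbT^{kr}:\text{$\|\alp_{jl}-a_{jl}/q\|\le YB^{-j}$ for all $j,l$}\},
\]
with $1\le a_{jl}\le q\le Y$ and $\gcd(q,\bfa)=1$. These boxes are disjoint, and
\begin{equation}\label{6.1}
\mes \grM(Y)\ll Q^{2kr+1}B^{-rK}\le B^{1/8-rK}.
\end{equation}
Let $\grm$ be the complement of $\grM(Q)$. Besides the minor arc estimate, we record an absolute bound that will show the singular series and integral to converge.

\begin{lemma}\label{lemma6.1}
There is a number $\del>0$ such that both
\[
\int_\grm F(\bfgam_1)\cdots F(\bfgam_s)e(-\bfalp\cdot \bfh)\d\bfalp \quad \text{and}\quad \int_{\grm\cap \grM(2Q)}|F(\bfgam_1)\cdots F(\bfgam_s)|\d\bfalp
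\]
are $O(B^{ws-rK-\del})$.
\end{lemma}

\begin{proof}
By (\ref{5.1}), it is enough to obtain bounds of this shape for $\Xi_\bflam(\grm)$ and $\Xi_\bflam^*(\grm\cap \grM(2Q))$, for every $\bflam$.

Consider first the terms with $u\ge \ome$. If $\Delta<0$, then $\Delta\le -1$, and Lemma \ref{lemma5.1} gives $\Xi_\bflam^*\ll B^{ws-rK-\ome+\eps}$. If $\Delta\ge 0$ and $\tau\ge \tau_0$, then Lemma \ref{lemma5.2} gives $\Xi_\bflam^*\ll B^{ws-rK-c_kr\ome+\eps}$. If $\Delta\ge 0$ and $\tau<\tau_0$, then the latter bound holds for $\Xi_\bflam$. In this last case one factor of $\calF$ is $O(B^{w-1/4})$, and the others are at most $B^w$ in modulus. So (\ref{6.1}) yields
\[
\Xi_\bflam^*(\grM(2Q))\ll B^{ws-rK-1/8}.
\]
Since $\Xi_\bflam(\grm)=\Xi_\bflam-\Xi_\bflam(\grM(Q))$, this case too is satisfactory.

There remain the terms with $u<\ome$. We claim that for $\bfalp\in \grm$, fewer than $r$ indices $i$ satisfy $|f(\bfgam_i)|\ge \frac12B^{1-\ome}$. Otherwise Lemma \ref{lemma2.2} supplies $q\ll B^{C_0r\ome}$ such that $\|q\gam_{ij}\|\ll B^{C_0r\ome-j}$ for $r$ values of $i$ and all $j$. Multiply $q$ by the moduli of the $k$ corresponding minors. Cramer's rule then gives a natural number $q'\ll B^{C_0r\ome}$ with $\|q'\alp_{jl}\|\ll B^{C_0r\ome-j}$ for all $j$ and $l$. As $C_0r\ome<\sigma$, this puts $\bfalp$ in $\grM(Q)$, and the claim follows.

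For each $\bfalp\in \grm$, therefore, one of the $r+m$ largest entries $\lam_i$ has $g_{\lam_i}(\bfgam_i)=0$. When $w=1$, it follows that $\Xi_\bflam^*(\grm)=0$. When $w=2$, we see from (\ref{2.5}) that for this index
\[
\int_0^1|F_{\lam_i,\bet_i}(\bfgam_i)|\d\bet_i\le B.
\]
We sum over the possible indices $i$, and bound the other factors by $B^2$. At least $r$ of these have $\lam_j\ge B^{\tau}$, and we use them to estimate the measure of the support, as in Lemma \ref{lemma5.1}. Hence
\[
\Xi_\bflam^*(\grm)\ll B^{2s-1-2rK\tau+\eps}\le B^{2s-rK-1+2rK\ome+\eps}\ll B^{2s-rK-1/2},
\]
which settles the last case.
\end{proof}

We turn to the major arcs. The linear forms $\bfgam_i$ make sense also on $\dbR^{kr}$. For $\bfa\in \dbZ^k$ and $\bftet\in \dbR^k$, write
\[
S(q,\bfa)=\sum_{x=1}^qe(\psi(x;\bfa)/q)\quad \text{and}\quad I(\bftet)=\int_0^1e(\psi(x;\bftet))\d x,
\]
and define
\begin{align*}
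\grS(\bfh;Y)&=\sum_{q\le Y}\ \sum_{\substack{1\le a_{jl}\le q\\ \gcd(q,\bfa)=1}}e(-\bfa\cdot \bfh/q)\prod_{i=1}^s\bigl( q^{-1}S(q,\bfgam_i(\bfa))\bigr)^{[w]},\\
\grJ(\bfh;Y)&=\int_{[-Y,Y]^{kr}}e\Bigl( -\sum_{j,l}\xi_{jl}h_{jl}B^{-j}\Bigr) \prod_{i=1}^sI(\bfgam_i(\bfxi))^{[w]}\d\bfxi .
\end{align*}
The singular series $\grS(\bfh)$ and singular integral $\grJ(\bfh)$ are the limits of these expressions as $Y\to \infty$.

\begin{lemma}\label{lemma6.2}
Suppose that $ws\ge (2K-c_k)r$. Then $\grS(\bfh)$ and $\grJ(\bfh)$ converge absolutely, and for some $\del>0$ one has
\[
R(B)=\grS(\bfh)\grJ(\bfh)B^{ws-rK}+O(B^{ws-rK-\del}).
\]
\end{lemma}

\begin{proof}
On a box of $\grM(Y)$, write $\alp_{jl}=a_{jl}/q+\xi_{jl}B^{-j}$. Summation in residue classes modulo $q$, as in \cite[Theorem 7.2]{Vau1997}, shows that
\[
f(\bfgam_i)=Bq^{-1}S(q,\bfgam_i(\bfa))I(\bfgam_i(\bfxi))+O(Q^2).
\]
In view of (\ref{6.1}), for $Y\in \{Q,2Q\}$ we obtain
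\begin{equation}\label{6.2}
\int_{\grM(Y)}F(\bfgam_1)\cdots F(\bfgam_s)e(-\bfalp\cdot \bfh)\d\bfalp =B^{ws-rK}\bigl( \grS(\bfh;Y)\grJ(\bfh;Y)+O(B^{-1/2})\bigr).
\end{equation}

Let $\grS^*(Y)$ and $\grJ^*(Y)$ be formed from $\grS(\bfh;Y)$ and $\grJ(\bfh;Y)$ by taking the absolute value of each summand and of the integrand. They depend on neither $\bfh$ nor $B$. The argument leading to (\ref{6.2}) also evaluates the integral of $|F(\bfgam_1)\cdots F(\bfgam_s)|$ over $\grM(Y)$, with main term $B^{ws-rK}\grS^*(Y)\grJ^*(Y)$. The second estimate of Lemma \ref{lemma6.1} therefore shows that, for some $\del_1>0$,
\begin{equation}\label{6.3}
\grS^*(2Q)\grJ^*(2Q)-\grS^*(Q)\grJ^*(Q)\ll Q^{-\del_1}.
\end{equation}
This holds for every large integer $Q$, since we may take $B=Q^{20kr}$. Both $\grS^*(Y)$ and $\grJ^*(Y)$ are non-decreasing, and both are positive at $Y=1$. It follows from (\ref{6.3}) that $\grS^*(2Q)-\grS^*(Q)$ and $\grJ^*(2Q)-\grJ^*(Q)$ are $O(Q^{-\del_1})$. Summing over dyadic ranges, we see that the series and integral converge absolutely, and that their tails beyond $Y$ are $O(Y^{-\del_1})$. The lemma now follows from (\ref{6.2}) with $Y=Q$, together with the first estimate of Lemma \ref{lemma6.1}.
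\end{proof}

The case $w=1$ of Lemma \ref{lemma6.2} is the asymptotic formula in Theorem \ref{theorem1.1}. For the final assertion of that theorem, take $\bfh={\mathbf 0}$. Changing the signs of some of the variables preserves high non-singularity, and leaves $\grS({\mathbf 0})$ unaltered. We sum the asymptotic formula over the $2^s$ choices of sign. The singular integrals add up to the singular integral for the box $[-1,1]^s$. By absolute convergence, the latter is the real density of solutions in this box, and $\grS({\mathbf 0})$ is the absolutely convergent product of the $p$-adic densities. The equations being homogeneous, the given local solutions may be scaled to lie in $(-1,1)^s$ and in $\dbZ_p^s$. The implicit function theorem and Hensel's lemma then show that all of these densities are positive. Theorem \ref{theorem1.1} is thus established.

\section{The paucity problem}
It remains to prove Theorem \ref{theorem1.2}. We classify the solutions of (\ref{1.2}) according to the set $\calI$ of indices $i$ with $x_i\ne y_i$. Let $R_\calI(B)$ be the number of solutions of the system obtained from (\ref{1.2}) by retaining only the terms with $i\in \calI$, subject to $1\le x_i,y_i\le B$ and $x_i\ne y_i$ for all $i\in \calI$. Then
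\begin{equation}\label{7.1}
M_s(B)=B^s+\sum_{\emptyset\ne \calI\subseteq \{1,\ldots ,s\}}B^{s-|\calI|}R_\calI(B).
\end{equation}

\begin{lemma}\label{lemma7.1}
For every non-empty set $\calI$ one has $R_\calI(B)\ll B^\eps (B^{2|\calI|-rK}+B^{|\calI|-c_kr})$.
\end{lemma}

\begin{proof}
When $|\calI|\le r$, the linear equations force $x_i=y_i$ for all $i\in \calI$, and so $R_\calI(B)=0$. When $r<|\calI|<r+m$, fix $|\calI|-r$ of the pairs $(x_i,y_i)$. For each remaining pair, the linear and quadratic equations determine $x_i-y_i$ and $x_i^2-y_i^2$. Since $x_i\ne y_i$, they determine the pair itself. Hence
\[
R_\calI(B)\le B^{2(|\calI|-r)}\le B^{|\calI|-r/2}.
\]
Finally, when $|\calI|\ge r+m$, we apply Lemma \ref{lemma5.3} with $w=2$ to the columns indexed by $\calI$, which again form highly non-singular matrices.
\end{proof}

By Lemma \ref{lemma7.1}, the term of (\ref{7.1}) corresponding to $\calI$ is
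\begin{equation}\label{7.2}
O\bigl( B^{s+|\calI|-rK+\eps}+B^{s-c_kr+\eps}\bigr).
\end{equation}
If $2s<(2K-c_k)r$, then $2s-rK<s-c_kr/2$, and the second assertion of Theorem \ref{theorem1.2} follows at once.

If instead $2s\ge (2K-c_k)r$, then $s-c_kr\le 2s-rK-c_kr/2$. By (\ref{7.2}), the proper subsets $\calI$ contribute $O(B^{2s-rK-\del})$ to (\ref{7.1}), for some $\del>0$. The term with $\calI=\{1,\ldots ,s\}$ is $R(B)$ with $w=2$ and $\bfh={\mathbf 0}$, and this is evaluated in Lemma \ref{lemma6.2}. We arrive at the formula
\[
M_s(B)=B^s+\calC B^{2s-rK}+O(B^{2s-rK-\del}),
\]
with $\calC=\grS({\mathbf 0})\grJ({\mathbf 0})$. For $w=2$ the terms of the series are non-negative and the first is $1$. The integrand is non-negative and continuous, and equals $1$ at the origin. Hence $\calC>0$, and the proof of Theorem \ref{theorem1.2} is finished.

\end{document}
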